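\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{CONJ}[THM]{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\s}{\mathfrak{s}}

\begin{document}

\title{On the representations of $Aut(F_n)$ of dimension less than $2^n-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

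\begin{abstract}
We show that, for $n$ large, every complex representation of $Aut(F_n)$ of dimension less than $2^n-2$ is an iterated extension of direct summands of the bivariant modules $Hom(H^{\otimes l},H^{\otimes q})$, where $H=H_1(F_n;\C)$. In particular the group $IA_n$ acts unipotently. The bound is optimal. We deduce that the extensions between irreducible representations in this range are all given by Kawazumi's class $h_1$, and that the smallest non-trivial unitary representation of $SAut(F_n)$ has dimension $2^n-2$.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the finite-dimensional complex representations of the automorphism group $Aut(F_n)$ of a free group, and the place occupied among them by the bivariant modules
$$B_{l,q}:=Hom(H^{\otimes l},H^{\otimes q}),\qquad H=H_1(F_n;\C).$$

In \cite{Kaw}, Kawazumi constructed a class $h_1\in H^1(Aut(F_n);B_{1,2})$ extending the first Johnson homomorphism. Following computations of Djament and Vespa \cite{DV}, Djament \cite{Dja} and Randal-Williams \cite{RW}, Kawazumi and Vespa \cite{KV} organized the stable cohomology with coefficients in the $B_{l,q}$ into a wheeled PROP $\mathcal{H}$. They reformulated a conjecture of Djament as a presentation of $\mathcal{H}$ with the single generator $h_1$, and this conjecture was proved by Lindell \cite{Lin}.

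These results concern coefficients which come from functors, and one would like to know how much of the representation theory of $Aut(F_n)$ they cover. For $GL_n(\Z)$ the corresponding question is answered by superrigidity. The group $Aut(F_n)$ has many more representations: see Gilman \cite{Gil} for its finite quotients, and Grunewald and Lubotzky \cite{GL} for the representations coming from finite covers. To our knowledge, they have been classified only in very small dimensions. Potapchik and Rapinchuk \cite{PR} determined those of dimension at most $2n-2$. Kielak \cite{Kie} proved that, for $n\geq 6$, the representations of $Out(F_n)$ of dimension less than $\binom{n+1}{2}$ factor through $GL_n(\Z)$. This last conclusion already fails in dimensions polynomial in $n$, as the examples of Turchin and Willwacher \cite{TW} show.

Let $IA_n$ be the kernel of $Aut(F_n)\to GL_n(\Z)$ and let $\G_n=SAut(F_n)$ be the preimage of $SL_n(\Z)$. Our main result says that the bivariant modules account for all representations up to an exponential threshold.

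\begin{THM}[Theorem \ref{main}] \label{A}
Let $n\geq 250$ and let $V$ be a representation of $Aut(F_n)$, or of $\G_n$, with
$$\dim V<2^n-2.$$
Then every composition factor of $V$ is a direct summand of some $B_{l,q}$, and $IA_n$ acts through a unipotent group of nilpotency class at most $n-7$. For every $n\geq 8$ the same holds if $\dim V<2^{n-7}$.
\end{THM}

The bound $2^n-2$ is optimal: the functions of sum zero on $\FF_2^n\setminus\{0\}$ form an irreducible representation of this dimension, on which $\G_n$ acts through $SL_n(\FF_2)$.

The class $h_1$ then governs the extensions between arbitrary irreducible representations in this range. Put $U=Hom(H,\Lambda^2H)$.

\begin{COR}[Corollary \ref{ext}]
Let $n\geq 250$ and let $V,W$ be irreducible representations of $Aut(F_n)$ of dimension less than $2^n-2$. The class $h_1$ induces an isomorphism
$$Hom_{Aut(F_n)}(U\otimes V,W)\xrightarrow{\simeq}Ext^1_{Aut(F_n)}(V,W).$$
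\end{COR}

In higher degrees, we obtain that $\mathcal{H}$ contains the stable cohomology of every irreducible representation of polynomially bounded dimension, up to a twist by the determinant (Corollary \ref{poly}). We also obtain:

\begin{COR}[Corollary \ref{unitary}]
For $n\geq 250$, the smallest dimension of a non-trivial unitary representation of $\G_n$ is $2^n-2$.
\end{COR}

The proof of Theorem \ref{A} is organized around the \emph{root subgroup} of $\G_n$, which consists of the automorphisms $x_n\mapsto x_nw$ for $w\in F_{n-1}$. We say that a linear or projective representation is \emph{of unipotent type} if the image of this subgroup is unipotent. Put
$$b(n)=2^{n-7}\ \text{ for } n<200,\qquad b(n)=2^n\ \text{ for } n\geq 200.$$

\begin{THM}[Theorem \ref{unip}] \label{B}
For $n\geq 8$, the group $IA_n$ is in the kernel of every irreducible projective representation of $\G_n$ of unipotent type and of dimension less than $b(n)$.
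\end{THM}

We first show, with no hypothesis on the dimension, that $IA_{n-1}$ has unipotent image. The passage to $IA_n$ requires a bound, slightly less than $n$, for the nilpotency class of this image. A longer unipotent action on a space of dimension less than $2^n$ would have to run through consecutive exterior powers. On these, generators of $IA_{n-1}$ with disjoint supports anticommute, whereas in the group they commute.

\begin{THM}[Theorem \ref{other}] \label{C}
For $n\geq 250$, every representation of $\G_n$ of dimension less than $2^n-2$ is of unipotent type.
\end{THM}

This is proved by induction on $n$, together with a lower bound for the irreducible representations of $F_n$ whose isomorphism class is $\G_n$-invariant. The induction uses Theorem \ref{B}, as well as the conjugacy relation with which Formanek and Procesi \cite{FP} proved that $Aut(F_n)$ is not linear.

The constant $250$ comes from rough estimates. The bound $2^n-2$ fails for $n=3$ and $n=4$, since $SL_3(\FF_2)$ and $SL_4(\FF_2)$ have representations of dimension $3$ and $7$. We expect these to be the only exceptions with $n\geq 3$.

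\begin{CONJ}
The description of the composition factors in Theorem \ref{A} holds in dimension less than $2^n-2$ for all $n\geq 5$.
\end{CONJ}

\tableofcontents

\textbf{Notation:} Representations are complex and finite-dimensional, and linear unless we call them projective. A subgroup of $GL(V)$ or $PGL(V)$ is \emph{unipotent} if its Zariski closure is. For a subgroup of $GL(V)$ this means that all the composition factors of $V$ are trivial. We identify the Lie algebra of $PGL(V)$ with $\mathfrak{sl}(V)$, so that the logarithm of a unipotent element of $PGL(V)$ is a nilpotent endomorphism of $V$.

The group $F_n$ has basis $x_1,\ldots,x_n$. The same letters denote the basis of $H$, and $x_i^*$ is the dual basis. For $J\subset\mathbf{n}=\{1,\ldots,n\}$, the subgroup $F_J$ is generated by the $x_j$ with $j\in J$. Its automorphisms are extended to $F_n$ by fixing the other generators; this defines $IA_J\subset IA_n$. We write $F^{(i)}=F_{\mathbf{n}\setminus\{i\}}$. Automorphisms are composed as maps, $[a,b]=aba^{-1}b^{-1}$, and $\gamma_k$ is the $k$-th term of the lower central series.

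\part{Recollections}

\section{Recollections on $Aut(F_n)$ and on rational representations}

\subsection{Root subgroups}
Let $n\geq 3$. For $w\in F^{(i)}$ consider the following automorphisms, which fix $x_j$ for $j\neq i$:
$$R_i(w):x_i\mapsto x_iw,\qquad L_i(w):x_i\mapsto w^{-1}x_i,\qquad C_i(w)=L_i(w)R_i(w).$$
The maps $R_i$, $L_i$ and $C_i$ are homomorphisms, and the images of $L_i$ and $R_i$ commute. We denote the product of these two images by $L_i\times R_i$. For $\phi\in Aut(F^{(i)})$ we have
\begin{equation}\label{conj}
\phi R_i(w)\phi^{-1}=R_i(\phi(w)),\qquad \phi L_i(w)\phi^{-1}=L_i(\phi(w)).
\end{equation}
The subgroups $R_i(F^{(i)})$ and $L_i(F^{(i)})$ are all conjugate in $\G_n$, by signed permutations of the basis. In particular, inverting $x_1$ and $x_n$ exchanges the two factors of $L_n\times R_n$. In a representation of unipotent type, each $L_i\times R_i$ therefore has unipotent image.

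The group $\G_n$ is generated by the \emph{Nielsen automorphisms} $R_i(x_j)$ and $L_i(x_j)$. For distinct $i,j,k$, formula (\ref{conj}) gives
\begin{equation}\label{comm}
R_i(x_j)=[R_i(x_k)^{-1},R_k(x_j)],\qquad L_i(x_j)=[L_i(x_k)^{-1},R_k(x_j)].
\end{equation}
So $\G_n$ is perfect, and it is generated by the Nielsen automorphisms involving the index $n$.

\begin{thm}\label{IA}
\begin{enumerate}
\item \cite{Mag} The group $IA_n$ is generated by the elements $C_i(x_j)$ and $R_i([x_j,x_k])$ with $j<k$, called the Magnus generators.
\item (Cohen--Pakianathan, Farb, Kawazumi; see \cite{Kaw}) The first Johnson homomorphism induces an equivariant isomorphism $H_1(IA_n;\C)\simeq U=H^*\otimes\Lambda^2H$. It sends the Magnus generators, up to sign, to $x_i^*\otimes x_i\wedge x_j$ and $x_i^*\otimes x_j\wedge x_k$. Its composite with the inclusion $U\subset B_{1,2}$ is the restriction of $h_1$ to $IA_n$.
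\end{enumerate}
\end{thm}

\subsection{Representations of special linear groups}
In this subsection $H=\C^m$ and $m\geq 3$.

\begin{thm}[see \cite{Ste}] \label{Steinberg}
A homomorphism from $SL_m(\Z)$ to a complex linear algebraic group which sends the elementary matrices to unipotent elements extends to a morphism of algebraic groups defined on $SL_m(\C)$.
\end{thm}

Indeed, the logarithms $X_{ij}$ of these elements satisfy $[X_{ij},X_{jk}]=X_{ik}$ for $i\neq k$, and $[X_{ij},X_{kl}]=0$ for $j\neq k$ and $i\neq l$. These relations present $\mathfrak{sl}_m(\C)$.

\begin{thm}\cite{TZ} \label{TZ}
For $m\geq 5$, a non-trivial complex representation of $SL_m(\FF_2)$ has dimension at least $2^m-2$.
\end{thm}

Let $T_k\subset H^{\otimes k+1}\otimes H^*$ be the space of traceless tensors, i.e. the common kernel of the $k+1$ contractions. Let $H'$ be spanned by $x_1,\ldots,x_{m-1}$ and let $P\subset GL_m(\C)$ be its stabilizer. For $m\geq k+2$, the irreducible summands of $T_k$ have highest weights $(\lambda,0,\ldots,0,-1)$, where $\lambda$ is a partition of $k+1$, with the same multiplicity as $\lambda$ has in $H^{\otimes k+1}$ \cite{Koi}. So the invariants of the unipotent radical of $P$ in $T_k$ are $H'^{\otimes k+1}\otimes x_m^*$, and highest weight theory gives the following.

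\begin{prop}\label{traceless}
Let $m\geq k+2$. The space $T_k$ is spanned by the tensors $v_0\otimes\ldots\otimes v_k\otimes\xi$ with $\xi(v_i)=0$ for all $i$. Every $P$-equivariant map from $H'^{\otimes k+1}\otimes x_m^*$ to a rational representation of $GL_m(\C)$ extends to a $GL_m(\C)$-equivariant map on $T_k$.
\end{prop}

A rational representation of $SL_m(\C)$ has \emph{central degree} $j\in\{0,\ldots,m-1\}$ if each scalar matrix $\zeta\in SL_m(\C)$ acts by $\zeta^j$. Central degrees add modulo $m$ under tensor products, and $U$ has central degree $1$.

\begin{lm}\label{dim}
An irreducible rational representation of central degree $j$ has dimension at least $\binom mj$. If $2\leq j\leq m-2$ and the representation is not $\Lambda^jH$, its dimension is at least $m\cdot\min\{\binom{m-1}{j-2},\binom{m-1}{j+1}\}$.
\end{lm}
\begin{proof}
Normalize the highest weight $\lambda\in\Z^m$ so that its coordinates have sum $j$. It dominates $(1^j,0^{m-j})$. If it differs from this weight, then $\lambda_1\geq 2$ or $\lambda_m\leq-1$. In the first case it dominates $(2,1^{j-2},0^{m-j+1})$, and in the second it dominates $(1^{j+1},0^{m-j-2},-1)$. The stated bounds are the sizes of the $\mathfrak{S}_m$-orbits of these three weights.
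\end{proof}

\part{Representations of unipotent type}

\section{Supports in the graded Lie algebra of $IA_m$}
In this section the free group has rank $m\geq 3$. Let $\q=\bigoplus_k\q_k$ be the graded Lie algebra with
$$\q_k=(\gamma_kIA_m/\gamma_{k+1}IA_m)\otimes\C.$$
It is a quotient of the free Lie algebra on $\q_1=U$ by a graded $SL_m(\Z)$-stable ideal, so the action of $GL_m(\Z)$ extends to a rational action of $GL_m(\C)$. An element of $\q$ is \emph{supported on} $J\subset\mathbf{m}$ if it comes from the corresponding Lie algebra of $IA_J$. Such elements form a subalgebra, stable under the general linear group on the coordinates $J$. Our aim is the following statement.

\begin{prop}\label{support}
For $m\geq k+5$, the space $\q_k$ is spanned by elements supported on proper subsets of $\mathbf{m}$.
\end{prop}

Generators of $\q_k$ in a stable range were studied by Satoh \cite{Sat}, and bounds on supports play a central role in \cite{CEP}. We give a direct proof of the statement we need.

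For $w,w'\in F^{(d)}$ we have $[C_d(w'),R_d(w)]=R_d([w',w])$. By induction, $R_d(\gamma_{k+1}F^{(d)})\subset\gamma_kIA_m$. We call the classes of these automorphisms in $\q_k$ \emph{root elements}. They are linear combinations of the classes $r_d(i_0,\ldots,i_k)$ of
$$R_d([x_{i_0},[x_{i_1},\ldots,[x_{i_{k-1}},x_{i_k}]\ldots]]),$$
where the indices $i_0,\ldots,i_k$, called the \emph{letters}, are different from $d$.

\begin{lm}\label{bracket}
Let $X=r_d(i_0,\ldots,i_k)$ and $X'=r_{d'}(i'_0,\ldots,i'_{k'})$. If $d$ is not a letter of $X'$, then $[X',X]$ is a root element.
\end{lm}
\begin{proof}
Let $R_d(w)$ and $\phi=R_{d'}(w')$ represent $X$ and $X'$. If $d=d'$, their commutator lies in $R_d(\gamma_{k+k'+2}F^{(d)})\subset\gamma_{k+k'+1}IA_m$, so the bracket is zero. Otherwise $\phi$ is an automorphism of $F^{(d)}$ which is the identity modulo $\gamma_{k'+1}F^{(d)}$. By (\ref{conj}) the commutator is $R_d(\phi(w)w^{-1})$, and $\phi(w)w^{-1}\in\gamma_{k+k'+1}F^{(d)}$.
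\end{proof}

\begin{lm}\label{theta}
For $m\geq k+2$ there is an equivariant map $\theta_k:T_k\to\q_k$ sending $x_{i_0}\otimes\ldots\otimes x_{i_k}\otimes x_d^*$ to $r_d(i_0,\ldots,i_k)$ whenever $d\notin\{i_0,\ldots,i_k\}$. Its image $\rr_k$ is spanned by elements supported on sets of cardinality $k+2$.
\end{lm}
\begin{proof}
For $d=m$ the formula defines a map $H'^{\otimes k+1}\otimes x_m^*\to\q_k$. The element $r_m(i_0,\ldots,i_k)$ is an iterated bracket of the classes of $C_m(x_{i_0}),\ldots,C_m(x_{i_{k-2}})$ and $R_m([x_{i_{k-1}},x_{i_k}])$. By Theorem \ref{IA} the map is therefore equivariant for $GL_{m-1}\times GL_1$. The $R_m(x_i)$ act trivially on its image and generate a Zariski dense subgroup of the unipotent radical of $P$. Proposition \ref{traceless} gives $\theta_k$, and the formula for the other values of $d$ follows by permuting the basis.

Let $T_k(J)$ be the space of traceless tensors involving only indices in $J$. If $|J|=k+2$, Proposition \ref{traceless} in rank $k+2$ shows that $\theta_k(T_k(J))$ is supported on $J$. It remains to see that these $T_k(J)$ span $T_k$.

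Let $t\in T_k$ be a weight vector. If its weight has a negative coordinate, $t$ involves at most $k+2$ indices. Otherwise the weight is non-zero on a set $J_0$ of at most $k$ coordinates, and $t=\sum_dt_d\otimes x_d^*$, where the $d$-th term involves only $J_0\cup\{d\}$. Fix $d_0\notin J_0$. For $d\notin J_0$, the difference between the $d$-th term and its image under the transposition $(d\ d_0)$ lies in $T_k(J_0\cup\{d,d_0\})$. Subtracting these differences from $t$ leaves an element of $T_k(J_0\cup\{d_0\})$.
\end{proof}

Put $\s_k=\rr_k+\sum_{a+b=k}[\rr_a,\rr_b]$.

\begin{lm}\label{closed}
For $2\leq k\leq m-3$ we have $[\rr_1,\s_{k-1}]\subset\s_k$.
\end{lm}
\begin{proof}
We must show that $[\rr_1,[\rr_a,\rr_b]]\subset\s_k$ for $1+a+b=k$. The space $T_1\otimes T_a\otimes T_b$ is spanned by products of three tensors as in Proposition \ref{traceless}, with non-zero covectors. These are parametrized by an irreducible variety. We may thus restrict to the dense open subset on which the $k+3$ vectors involved are linearly independent. Using $GL_m(\C)$ we make them distinct basis vectors, and we expand the three covectors in the dual basis. It is therefore enough to consider $[Y,[X,X']]$, where
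$$Y=r_e(\ldots),\qquad X=r_d(\ldots),\qquad X'=r_{d'}(\ldots)$$
have disjoint sets of letters.

If $d$ is not a letter of $X'$, or $d'$ is not a letter of $X$, then $[X,X']\in\rr_{k-1}$ by Lemma \ref{bracket}. Otherwise neither $d$ nor $d'$ is a letter of $Y$. Then $[Y,X]$ and $[Y,X']$ are root elements, and we conclude by the Jacobi identity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{support}]
Let $\mathfrak{i}_k\subset\q_k$ be spanned by the classes of the conjugations by elements of $\gamma_kF_m$. These spaces form an ideal, and $U=\rr_1\oplus\mathfrak{i}_1$, since $\rr_1$ is the traceless part of $U$. As $\q$ is generated by $U$, Lemma \ref{closed} gives $\q_k=\s_k+\mathfrak{i}_k$.

By Lemma \ref{theta}, $\s_k$ is spanned by elements supported on at most $k+4$ indices. The space $\mathfrak{i}_k$ is spanned by conjugations by elements $w\in\gamma_kF_J$ with $|J|\leq k$. Such a conjugation is the product of its restriction to $F_J$ and of the $C_i(w)^{-1}$ for $i\notin J$. Each factor lies in $\gamma_kIA_{J'}$ for some $J'$ with $|J'|\leq k+1$.
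\end{proof}

\section{The nilpotency class of a unipotent action}
In this section we show that a long unipotent action of $IA_m$ requires a large dimension.

\begin{prop}\label{class}
Let $m\geq 7$. Let $V$ be a projective representation of $\G_m$ in which the Nielsen automorphisms are unipotent and $IA_m$ has unipotent image. If $\gamma_{m-6}IA_m$ acts non-trivially, then $\dim V\geq b(m+1)$.
\end{prop}

Let $\mathbf{G}$ and $\mathbf{N}$ be the Zariski closures of the images of $\G_m$ and $IA_m$, with Lie algebras $\g$ and $\n$. Theorem \ref{Steinberg}, applied to $\mathbf{G}/\mathbf{N}$, gives a morphism $\mathfrak{sl}_m\to\g/\n$. The layers $V_i=\n^iV/\n^{i+1}V$ are thus rational representations of $SL_m(\C)$. The equivariant surjection $U\to\n/[\n,\n]$ gives equivariant surjections $U\otimes V_i\to V_{i+1}$.

By hypothesis $V_{m-6}\neq 0$. Taking components of suitable central degrees, we obtain non-zero direct summands $W_i\subset V_i$ for $0\leq i\leq m-6$, whose central degrees are consecutive modulo $m$, together with surjections
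\begin{equation}\label{layers}
U\otimes W_i\to W_{i+1}.
\end{equation}

\begin{lm}\label{three}
If $W_i$ has central degree $j$ with $2\leq j\leq m-4$ and $i\leq m-8$, then one of $W_i$, $W_{i+1}$, $W_{i+2}$ has an irreducible summand which is not an exterior power of $H$.
\end{lm}
\begin{proof}
Suppose that $W_{i+t}=\Lambda^{j+t}H\otimes M_t$ for $t=0,1,2$, where the $M_t$ are vector spaces. On the exterior algebra, let $\varepsilon_a$ be the product with $x_a$ and let $\iota_a$ be the contraction with $x_a^*$. Define two equivariant maps from $U$ to the operators of degree one:
$$D(x_a^*\otimes x_b\wedge x_c)=\varepsilon_b\varepsilon_c\iota_a,\qquad E(x_a^*\otimes x_b\wedge x_c)=\delta_{ab}\varepsilon_c-\delta_{ac}\varepsilon_b.$$
The module $U$ has two irreducible summands, and $Hom(\Lambda^pH,\Lambda^{p+1}H)$ is multiplicity-free by the Pieri rule. So $D$ and $E$ span the equivariant maps from $U$ to this space, for $p=j$ and $p=j+1$. Hence $u\in U$ acts on $W_i$ and on $W_{i+1}$ by
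$$D(u)\otimes A+E(u)\otimes B\qquad\text{and}\qquad D(u)\otimes A'+E(u)\otimes B'$$
for some linear maps $A,B:M_0\to M_1$ and $A',B':M_1\to M_2$.

Let $u,u'$ be the classes of two Magnus generators involving disjoint sets of indices. These generators commute, so $u'u=uu'$ on $W_i$. But $D(u)$ and $E(u)$ anticommute with $D(u')$ and $E(u')$, so $u'u=-uu'$. Therefore $u'u=0$ on $W_i$.

The map $E$ vanishes on the generators $R_a([x_b,x_c])$. Taking both generators of this kind, we have $D(u')D(u)\neq 0$ on $\Lambda^jH$, whence $A'A=0$. Taking exactly one generator of the form $C_a(x_b)$ then gives $A'B=0$ and $B'A=0$. Taking both of this form gives $B'B=0$. So the composite $U\otimes U\otimes W_i\to W_{i+2}$ is zero, which contradicts the surjectivity of (\ref{layers}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{class}]
The $W_i$ have distinct central degrees. In increasing order, the numbers $\binom mj$ for $0\leq j<m$ are the $\binom{m}{\lceil i/2\rceil}$ for $0\leq i<m$. By Lemma \ref{dim},
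$$\dim V\geq\sum_{i=0}^{m-6}\binom{m}{\lceil i/2\rceil}\geq\sum_{i=0}^{m-6}\binom{m-6}{\lfloor i/2\rfloor}=2^{m-6}.$$

Suppose now that $m\geq 199$ and put $h=\lfloor m/2\rfloor$. The $W_i$ miss exactly five consecutive central degrees. So three consecutive $W_i$ have central degrees $h-5,h-4,h-3$ or $h+3,h+4,h+5$. Lemmas \ref{three} and \ref{dim} give $\dim V\geq m\binom{m-1}{h-7}$. We have $\binom{m-1}{h}\geq 2^{m-1}/\sqrt{2m}$, and
$$\binom{m-1}{h-7}\Big/\binom{m-1}{h}\geq\prod_{i=0}^6\frac{h-i}{h+i+1}\geq 1-\frac{49}{h+1}\geq\frac12.$$
Hence $\dim V\geq 2^{m-2}\sqrt{m/2}\geq 2^{m+1}$.
\end{proof}

\section{The action of $IA_n$}
In this section $n\geq 8$ and $\rho:\G_n\to PGL(V)$ is an irreducible projective representation of unipotent type. The Zariski closure $\mathbf{G}$ of its image is generated by unipotent subgroups, so it is connected. Its Lie algebra $\g\subset\mathfrak{sl}(V)$ acts irreducibly, so it is semisimple. By Schur's lemma, the adjoint action of $\mathbf{G}$ on $\g$ is faithful.

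\begin{prop}\label{corank}
The group $\rho(IA_{n-1})$ is unipotent.
\end{prop}
\begin{proof}
It suffices to find a $\G_{n-1}$-stable subspace which generates the Lie algebra $\g$ and on which $IA_{n-1}$ acts unipotently. Write $y=x_n$ and $H'=H_1(F_{n-1};\C)$.

Let $\mathfrak{u}$ be the Lie algebra of the closure of $\rho(L_n\times R_n)$. It is nilpotent and $\G_{n-1}$-stable, and $\mathfrak{u}/[\mathfrak{u},\mathfrak{u}]$ is a quotient of $H'\oplus H'$. So $IA_{n-1}$ acts unipotently on $\mathfrak{u}$.

For $j<n$ put $e_j^+=\log\rho(R_j(y))$ and $e_j^-=\log\rho(L_j(y))$. Let $M\subset\g$ be the $C_n(F_{n-1})$-submodule generated by these elements. By (\ref{comm}), $\mathfrak{u}$ and $M$ generate $\g$.

We claim that $M$ is $\G_{n-1}$-stable. Let $\phi$ be the Nielsen automorphism $x_1\mapsto x_1x_2$. It commutes with $L_1(y)$, and with $R_j(y)$ and $L_j(y)$ for $j\geq 3$. Moreover
\begin{align*}
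\phi R_1(y)\phi^{-1}&=R_1(x_2yx_2^{-1})=C_n(x_2)^{-1}R_1(y)C_n(x_2),\\
\phi R_2(y)\phi^{-1}&=R_2(y)\,R_1(x_2yx_2^{-1})^{-1},\\
\phi L_2(y)\phi^{-1}&=L_2(y)\,R_1(y),
\end{align*}
and in each of the last two lines the two factors on the right commute. Taking logarithms, $\phi$ sends each $e_j^\pm$ into $M$. As $\phi$ normalizes $C_n(F_{n-1})$, it preserves $M$. The relations for $x_1\mapsto x_2x_1$ are obtained by inverting $x_1,\ldots,x_{n-1}$, which exchanges $R_j(y)$ and $L_j(y)$. The same holds for all pairs of indices, and the claim follows.

Let $I$ be the augmentation ideal of the group algebra of $C_n(F_{n-1})$. Modulo $IM$, the automorphism $\phi$ acts by
$$e_2^+\mapsto e_2^+-e_1^+,\qquad e_2^-\mapsto e_2^-+e_1^+,$$
and fixes the other $e_j^\pm$. The automorphism $x_1\mapsto x_2x_1$ acts by the same formulas with the superscripts exchanged. Hence the elements $e_j^++e_j^-$ are invariant in $M/IM$, and the quotient of $M/IM$ by their span is a quotient of $H'^*$. So $IA_{n-1}$ acts unipotently on $M/IM$.

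Finally, $I^kM/I^{k+1}M$ is an equivariant quotient of $H'^{\otimes k}\otimes M/IM$. The ideal $I$ acts nilpotently, since $C_n(F_{n-1})\subset L_n\times R_n$. Thus $IA_{n-1}$ acts unipotently on $M$.
\end{proof}

\begin{thm}\label{unip}
If $\dim V<b(n)$, then $\rho(IA_n)$ is trivial.
\end{thm}
\begin{proof}
For a proper subset $J\subset\mathbf{n}$, the group $\rho(IA_J)$ is unipotent by Proposition \ref{corank}. Let $\n_J$ be the Lie algebra of its closure. By Proposition \ref{class} with $m=n-1$, we have $\gamma_{n-7}\n_J=0$.

Let $|K|=n-3$. Each $\gamma_k\n_K/\gamma_{k+1}\n_K$ is a quotient of the space $\q_k$ attached to $IA_K$, and it vanishes unless $k\leq|K|-5$. Proposition \ref{support} therefore gives
\begin{equation}\label{gap}
\n_K=\sum_{J\subsetneq K}\n_J.
\end{equation}

Put $\mathfrak{a}=\sum_{|J|=n-4}\n_J$. Consider a Nielsen automorphism with indices $i,j$, and a set $J$ of cardinality $n-4$. If $i,j\notin J$, the automorphism centralizes $\n_J$. Otherwise $J\cup\{i,j\}$ lies in a set $K$ of cardinality $n-3$, and the automorphism sends $\n_J$ into $\n_K$, which lies in $\mathfrak{a}$ by (\ref{gap}). So $\mathfrak{a}$ is an ideal of $\g$. Since $\g$ is semisimple, the form $tr_V(XY)$ is non-degenerate on $\mathfrak{a}$.

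Let $X\in\mathfrak{a}$ be the logarithm of the image of a Magnus generator. This generator involves at most three indices. So, for $|J|=n-4$, the element $X$ and the algebra $\n_J$ lie in a common $\n_{J'}$ with $|J'|=n-1$. The latter is strictly triangular in a suitable basis, hence $tr_V(XY)=0$ for all $Y\in\n_J$. It follows that $X=0$.
\end{proof}

\part{Representations which are not of unipotent type}

\section{The composition factors of the root subgroups}
We call a representation $\sigma$ of $F_n$ \emph{invariant} if $\sigma\circ\phi\simeq\sigma$ for all $\phi\in\G_n$.

\begin{defn}
Let $u(n)$ be the smallest dimension of a representation of $\G_n$ which is not of unipotent type. Let $e(n)$ be the smallest dimension of a non-trivial irreducible invariant representation of $F_n$, with $e(n)=\infty$ if there is none.
\end{defn}

A non-trivial permutation representation is not of unipotent type. Hence an orbit of $\G_n$ which is not a point has at least $u(n)$ elements. This section is devoted to the following inequality.

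\begin{prop}\label{rec-u}
For $n\geq 8$ we have
$$u(n)\geq\min\{2^n-2,\ b(n),\ 4u(n-1),\ 2e(n-1)\}.$$
\end{prop}

From now on we identify $L_n\times R_n$ with $F_{n-1}\times F_{n-1}$. Its irreducible representations are the exterior tensor products $\alpha\boxtimes\beta$ of irreducible representations of $F_{n-1}$.

\begin{lm}\label{orbit}
Let $n\geq 4$ and let $\chi$ be a surjection from $F_{n-1}$ onto a non-trivial abelian group $A$. The $\G_{n-1}$-orbit of $\chi$ has $2^{n-1}-1$ elements if $|A|=2$, and at least $2^n$ elements otherwise.
\end{lm}
\begin{proof}
The case $|A|=2$ is clear. Otherwise $A$ surjects onto $\Z/p$ with $p$ an odd prime, onto $\Z/4$, or onto $(\Z/2)^2$. The group $SL_{n-1}(\Z)$ is transitive on the surjections from $\Z^{n-1}$ to each of these groups. Their numbers are $p^{n-1}-1$, $4^{n-1}-2^{n-1}$ and $(2^{n-1}-1)(2^{n-1}-2)$.
\end{proof}

\subsection{Representations of type $\Theta$}
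For $n\geq 4$, a representation $V$ of $\G_n$ is \emph{of type $\Theta$} if its non-trivial composition factors under $L_n\times R_n$ are the $\theta\boxtimes\theta$, each occurring once, where $\theta$ runs over the characters of order two of $F_{n-1}$. These characters form a single orbit, so exactly one $\G_n$-composition factor of $V$ is again of type $\Theta$.

For a character $\eta\neq 1$, the K\"unneth formula gives $H^1(F_{n-1}\times F_{n-1};\eta\boxtimes\eta)=0$. A representation of type $\Theta$ therefore splits under $L_n\times R_n$ as
\begin{equation}\label{split}
V=V_0\oplus\bigoplus_\theta V_\theta,
\end{equation}
where the action on $V_0$ is unipotent and the $V_\theta$ are lines. The group $\G_{n-1}$ preserves $V_0$ and permutes the lines.

\begin{lm}\label{descent}
If $V$ is of type $\Theta$ and $n\geq 5$, then $V_0$ is a representation of $\G_{n-1}$ of type $\Theta$. Consequently, for $n\geq 4$, a representation of type $\Theta$ has dimension at least $2^n-n-5$.
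\end{lm}
\begin{proof}
The subgroup $Q=L_{n-1}(F_{n-2})\times R_{n-1}(F_{n-2})$ is conjugate to $L_n(F_{n-2})\times R_n(F_{n-2})$. So its non-trivial composition factors on $V$ are the $\eta\boxtimes\eta$, each occurring twice, for $\eta$ a character of order two of $F_{n-2}$.

Fix $\eta$ and let $\theta,\theta'$ be its two extensions of order two to $F_{n-1}$. The plane $V_\theta\oplus V_{\theta'}$ is $Q$-stable; let $\kappa\boxtimes\kappa$ and $\kappa'\boxtimes\kappa'$ be its composition factors. If $\eta(w)=-1$, then $R_{n-1}(w)$ exchanges the two lines, so $\kappa(w)+\kappa'(w)=0$. Hence $\kappa\kappa'=\eta$. The stabilizer of $\eta$ in $\G_{n-2}$ preserves the pair $\{\kappa,\kappa'\}$, and it is transitive on the $2^{n-2}-2>2$ other characters of order two. Therefore $\{\kappa,\kappa'\}=\{1,\eta\}$.

One line remains, for which $\theta$ is trivial on $F_{n-2}$. On it $Q$ acts by a $\G_{n-2}$-invariant character, hence trivially. So each $\eta\boxtimes\eta$ occurs exactly once in $V_0$. By induction, $\dim V\geq\sum_{j=4}^n(2^{j-1}-1)=2^n-n-5$.
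\end{proof}

\begin{lm}\label{Theta}
For $n\geq 20$, a representation of type $\Theta$ has dimension at least $2^n-2$.
\end{lm}
\begin{proof}
Suppose that $\dim V<2^n-2$. We may assume that $V$ is irreducible. We have $\dim V_0\leq 2^{n-1}-2$. Consider the composition factors of $V_0$ under $(L_n\times R_n)\rtimes\G_{n-1}$. The normal unipotent subgroup $L_n\times R_n$ acts trivially on each of them. By Lemma \ref{descent}, one of them has dimension at least $2^{n-1}-n-4$, so the others have total dimension at most $n+2$. By (\ref{split}), it follows that
$$\mathrm{rank}(g-1)\leq n+2$$
for every $g\in L_n\times R_n$ in the kernel of all the $\theta\boxtimes\theta$. By conjugation this bound holds for the Magnus generators and for all conjugates of the $R_i(x_j)^{\pm2}$.

Let $N$ be the kernel of $\G_n\to SL_n(\FF_2)$. Its image in $SL_n(\Z)$ is generated by the squares of the elementary matrices and by $n-1$ diagonal matrices having two entries $-1$. Each of the latter is a product of three conjugates of such squares or their inverses, since
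$$-\begin{pmatrix}1&0\\0&1\end{pmatrix}=\begin{pmatrix}1&2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-2&1\end{pmatrix}\begin{pmatrix}-1&2\\-2&3\end{pmatrix}.$$
So $N$ is generated by fewer than $n^3$ elements satisfying the rank bound. The subrepresentation $\sum_{g\in N}(g-1)V$ thus has dimension at most $n^3(n+2)<2^{n-1}-1\leq\dim V$, and it must be zero. Then $V$ is a non-trivial representation of $SL_n(\FF_2)$, which contradicts Theorem \ref{TZ}.
\end{proof}

\subsection{Proof of Proposition \ref{rec-u}}
Let $V$ be a representation which is not of unipotent type. Its composition factors $\alpha\boxtimes\beta$ under $L_n\times R_n$ are permuted by $\G_{n-1}$, and by the element exchanging $L_n$ and $R_n$.

Suppose that one of them has dimension at least $2$, say with $\dim\alpha\geq 2$. Let $O$ be the $\G_{n-1}$-orbit of the class of $\alpha$. Then $\dim V\geq 2|O|\dim\alpha$. This is clear if $\dim\beta\geq 2$; if $\dim\beta=1$, the exchanged factors are new and double the count. If $|O|>1$ we obtain $\dim V\geq 4u(n-1)$. If $|O|=1$ we obtain $\dim V\geq 2e(n-1)$.

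Suppose that all the factors are characters. One of them is non-trivial, so $\dim V\geq 2^{n-1}-1$ by Lemma \ref{orbit}. This is at least $b(n)$ for $n<20$. Let $n\geq 20$ and assume that $\dim V<2^n-2$. By Lemma \ref{orbit}, applied to the homomorphisms $(\alpha,\beta)$, the non-trivial factors form a single orbit and have multiplicity one. They are of the form $\theta\boxtimes 1$, $1\boxtimes\theta$ or $\theta\boxtimes\theta$, with $\theta$ of order two. The first two forms can only occur together, so $V$ is of type $\Theta$. This contradicts Lemma \ref{Theta}. \qed

\section{Invariant representations of free groups}
We now establish the companion inequality for $e(n)$.

\begin{prop}\label{rec-e}
For $n\geq 8$ we have
$$e(n)\geq\min\{2^n-1,\ b(n),\ 4u(n-1),\ c\,e(n-1)\},$$
where $c=3$ if $e(n-1)\geq 4$, and $c=2$ otherwise.
\end{prop}
\begin{proof}
Let $\sigma:F_n\to GL(W)$ be non-trivial, irreducible and invariant. By Lemma \ref{orbit}, $\dim W\geq 2$. By Schur's lemma there is a projective representation $\rho$ of $\G_n$ on $W$ such that
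$$\rho(\phi)\sigma(w)\rho(\phi)^{-1}=\sigma(\phi(w)).$$
On inner automorphisms it is induced by $\sigma$, so it is irreducible and non-trivial on $IA_n$. Since $F_{n-1}$ is free, $\rho\circ R_n$ lifts to a linear representation $\pi$ of $F_{n-1}$. It commutes with $\sigma(F_{n-1})$ and satisfies the relation of Formanek and Procesi:
\begin{equation}\label{FP}
\sigma(x_n)^{-1}\pi(w)\sigma(x_n)=\sigma(w)\pi(w)\qquad(w\in F_{n-1}).
\end{equation}
We distinguish three cases, according to the composition factors of $\sigma|_{F_{n-1}}$.

\smallskip
\emph{Case 1: all the factors are trivial.} Let $\mathcal{A}$ be the linear span of $\sigma(F_{n-1})$. The algebra $End(W)$ is generated by $\mathcal{A}$ and $\sigma(x_n)\mathcal{A}$. The element $R_n(w)$ acts trivially on the first space, and on the second by $\sigma(x_n)a\mapsto\sigma(x_n)\sigma(w)a$. So the root subgroup acts unipotently on $End(W)$, and $\rho$ is of unipotent type. Theorem \ref{unip} gives $\dim W\geq b(n)$.

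\smallskip
\emph{Case 2: all the factors are characters, not all trivial.} Suppose that $\dim W\leq 2^n-2$. By Lemma \ref{orbit}, the non-trivial factors are the $2^{n-1}-1$ characters $\theta$ of order two, with a common multiplicity $\mu\leq 2$.

Assume that $\mu=1$. Let $a_\theta$ be the eigenvalue of $\pi(x_1)$ on the factor $\theta$. If $\phi\in\G_{n-1}$ fixes $x_1$, a lift of $\rho(\phi)$ commutes with $\pi(x_1)$ up to a scalar, and this scalar defines a character of the stabilizer of $x_1$. By (\ref{comm}) it is trivial on the $R_j(x_1)$ for $1<j<n$. These generate a group which is transitive on the $\theta$ with $\theta(x_1)=-1$. So all these $\theta$ give the same value $a_\theta=a$, and
$$tr\,\pi(x_1)-tr\,\sigma(x_1)\pi(x_1)=2^{n-1}a\neq 0.$$
This contradicts (\ref{FP}).

Assume that $\mu=2$, so that the trivial character does not occur. The restriction $\sigma|_{F_{n-1}}$ is not semisimple. Otherwise $\sigma(x_1)$ and $\sigma(x_2)$ would commute, and by invariance all the $\sigma(x_i)$ would commute. Let $\bigoplus_\theta W_0^\theta$ and $\bigoplus_\theta W_1^\theta$ be the isotypic decompositions of the first two layers of the radical filtration. Their extension class is a non-zero element of
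$$\bigoplus_{\theta,\theta'}H^1(F_{n-1};\theta\theta')\otimes Hom(W_0^\theta,W_1^{\theta'})$$
which is invariant under the kernel $\Delta$ of $\G_{n-1}\to SL_{n-1}(\FF_2)$. Hence, for some $\eta$ with $\eta^2=1$, the space $H^1(F_{n-1};\eta)$ has a non-zero $\Delta$-submodule of dimension at most $4$.

But this space is an irreducible $\Delta$-module of dimension at least $n-2>4$. For $\eta=1$ this follows from Zariski density. For $\eta\neq 1$, choose a basis with $\eta(x_{n-1})=-1$ and $\eta$ trivial on $F_{n-2}$. Restriction then identifies the space with $H^1(F_{n-2};\C)$, on which $\Delta\cap\G_{n-2}$ acts irreducibly. This contradiction shows that $\dim W\geq 2^n-1$.

\smallskip
\emph{Case 3: some factor has dimension at least two.} Consider the composition factors $\alpha\boxtimes\beta$ of $W$ for the commuting actions $\pi$ and $\sigma|_{F_{n-1}}$. We claim that one of them has $\dim\alpha\geq 2$ and $\dim\beta\geq 2$. If not, let $d$ be the total dimension of those with $\dim\alpha\geq 2$, and $d'>0$ the total dimension of those with $\dim\beta\geq 2$. The composition factors of dimension at least two then have total dimension $d$ in $\pi$, and $d+d'$ in $w\mapsto\sigma(w)\pi(w)$. This contradicts (\ref{FP}).

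Fix such a factor $\alpha\boxtimes\beta$. The group $\G_{n-1}$ permutes the composition factors, up to twisting their first component by a character. If $\beta$ is not invariant, we obtain $\dim W\geq 4u(n-1)$. If $\beta$ is invariant, then $\dim W\geq 2\dim\beta\geq 2e(n-1)$.

In this last case suppose that $\dim W<3\dim\beta$. Then $\dim\alpha=2$, and no other factor has second component $\beta$. So $\alpha$ is invariant up to twists, and the representation $\mathfrak{sl}(\alpha)$ is invariant. It is semisimple of dimension $3$, with no trivial summand. The perfect group $\G_{n-1}$ cannot permute the classes of its irreducible summands non-trivially, so $e(n-1)\leq 3$.
\end{proof}

\section{The induction}

\begin{thm}\label{other}
We have $u(n)\geq 2^{n-7}$ for $n\geq 7$, and $u(n)=2^n-2$ for $n\geq 250$.
\end{thm}
\begin{proof}
Starting from $u(7),e(7)\geq 1$, Propositions \ref{rec-u} and \ref{rec-e} give $u(n),e(n)\geq 2^{n-7}$ by induction.

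For $n\geq 200$ put $s_n=2^{192}(12/5)^{n-200}$. We claim that
$$u(n)\geq\min\{2^n-2,\ s_n\},\qquad e(n)\geq\min\{2^n-1,\ \tfrac65s_n\}.$$
For $n=200$ this follows from the first bound. For $n>200$ we have $b(n)=2^n$ and $c=3$. By the induction hypothesis,
\begin{align*}
4u(n-1)&\geq\min\{2^{n+1}-8,\ \tfrac53s_n\},\\
2e(n-1)&\geq\min\{2^n-2,\ s_n\},\\
3e(n-1)&\geq\min\{3\cdot2^{n-1}-3,\ \tfrac32s_n\},
\end{align*}
and the claim follows from the two propositions.

Since $(6/5)^{50}>2^8$, we have $s_n\geq 2^n$ for $n\geq 250$, so $u(n)\geq 2^n-2$. The functions of sum zero on $\FF_2^n\setminus\{0\}$ give the reverse inequality.
\end{proof}

\part{The classification}

\section{The main theorem and its consequences}

\begin{thm}\label{main}
Let $V$ be a representation of $Aut(F_n)$ or of $\G_n$. Suppose that $n\geq 250$ and $\dim V<2^n-2$, or that $n\geq 8$ and $\dim V<2^{n-7}$. Then every composition factor of $V$ is a direct summand of some $B_{l,q}$. The group $IA_n$ acts unipotently and $\gamma_{n-6}IA_n$ acts trivially.
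\end{thm}
\begin{proof}
By Theorem \ref{other}, $V$ is of unipotent type. Let $W$ be a composition factor of $V$ under $\G_n$. By Theorem \ref{unip}, $IA_n$ acts on $W$ by scalars. The Magnus generators lie in the groups $L_i\times R_i$, so they are unipotent, and hence act trivially on $W$. By Theorem \ref{Steinberg}, $W$ is the restriction of an irreducible rational representation of $SL_n(\C)$. It is thus the restriction of a $GL_n(\C)$-summand $\widetilde W$ of some $B_{l,q}$.

An irreducible representation of $Aut(F_n)$ containing $W$ is a quotient of the induced representation $\widetilde W\oplus(\widetilde W\otimes\det)$. As $\det=\Lambda^nH$, it is a direct summand of $B_{l,q}$ or of $B_{l,q+n}$.

Finally, $\dim V<b(n+1)$. By Proposition \ref{class} with $m=n$, the unipotent group $\gamma_{n-6}IA_n$ acts by scalars, hence trivially.
\end{proof}

\begin{rem}
The unipotence of $IA_n$ fails in dimension $2^n-1$. The group $Aut(F_n)$ acts on the sum of the lines $\det H^1(F_n;\theta)$, for $\theta$ of order two. If $\theta(x_1)=-1$ and $\theta(x_i)=1$ for $i>1$, then $C_2(x_1)$ acts by $-1$ on the corresponding line.
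\end{rem}

\begin{cor}\label{unitary}
For $n\geq 250$, the smallest dimension of a non-trivial unitary representation of $\G_n$ is $2^n-2$.
\end{cor}
\begin{proof}
A unitary representation of unipotent type is trivial on the Nielsen automorphisms, hence trivial. The representation of dimension $2^n-2$ in Theorem \ref{other} is unitary.
\end{proof}

We denote again by $h_1$ the image of Kawazumi's class under the projection of $B_{1,2}$ onto its direct summand $U$.

\begin{cor}\label{ext}
Let $n\geq 250$ and let $V,W$ be irreducible representations of $Aut(F_n)$ of dimension less than $2^n-2$. The map $f\mapsto f_*(h_1)$ is an isomorphism
$$Hom_{Aut(F_n)}(U,Hom(V,W))\xrightarrow{\simeq}Ext^1_{Aut(F_n)}(V,W).$$
\end{cor}
\begin{proof}
By Theorem \ref{main}, $E=Hom(V,W)$ is the restriction of a rational representation. An extension of $\C$ by $E$ over $SL_n(\Z)$ is rational by Theorem \ref{Steinberg}, so it splits. Hence $H^1(GL_n(\Z);E)=0$. By the inflation-restriction sequence and Theorem \ref{IA}, restriction to $IA_n$ embeds $H^1(Aut(F_n);E)$ in $Hom_{Aut(F_n)}(U,E)$. This embedding sends $f_*(h_1)$ to $f$.
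\end{proof}

Recall from \cite{KV} that $\mathcal{H}(q,l)$ is the stable cohomology with coefficients in $B_{l,q}$. By \cite{RWW} it agrees with the cohomology of $Aut(F_n)$ in degree $i$ when $n\geq 2i+l+q+3$. By \cite{Lin} it is concentrated in degree $q-l$.

\begin{cor}\label{poly}
Fix $d$ and $i$, and let $n$ be large enough. Let $V$ be an irreducible representation of $Aut(F_n)$ with $\dim V\leq n^d$. After tensoring with $\det$ if necessary, $V$ is a direct summand of $B_{l,q}$ with $l+q\leq d$. Then $H^i(Aut(F_n);V)$ is a direct summand of the degree $i$ part of $\mathcal{H}(q,l)$, and it vanishes unless $i=q-l$.
\end{cor}
\begin{proof}
By Theorem \ref{main}, $V$ has a highest weight $\lambda\in\Z^n$. Since $\det^2=1$ on $GL_n(\Z)$, we may assume after a twist that the coordinate of index $\lceil n/2\rceil$ is zero. If $\lambda$ has $t$ positive coordinates, or $t$ negative ones, then $t\leq n/2$ and $\dim V\geq\binom nt$. So $t\leq d$ for $n$ large.

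Suppose that $\sum_j|\lambda_j|>d$. Moving units from the non-zero coordinates to zero coordinates, we find a weight of $V$ having between $d+1$ and $2d+1$ non-zero coordinates. Its orbit has at least $\binom{n}{d+1}>n^d$ elements, which is impossible. So $\sum_j|\lambda_j|\leq d$, and $V$ is a direct summand of $B_{l,q}$ with $l+q\leq d$. The assertion on cohomology follows from the results recalled above.
\end{proof}

\end{document}
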